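\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Relaxation to a fat-tailed equilibrium and large deviations\\ for the focusing NLS equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been conjectured that a focusing nonlinearity drives a Gaussian wave field towards a non-Gaussian invariant measure with fat tails. We prove this for the focusing cubic Schr\"odinger equation on the circle, with no smallness assumption. The law of the solution converges to an invariant measure as $t\to\pm\infty$. For Gaussian data with exponentially decaying spectrum, the tails of this measure are exponential. We also find the large deviation rate for a wave of order one to emerge from small noise, at any diverging sequence of times. It is given by a minimization problem for the Zakharov--Shabat eigenvalues. The proof carries the phase synchronization method of Berti, Grande, Maspero and Staffilani to large invariant tori, where the cost of synchronization can be bounded independently of time.
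\end{abstract}

\tableofcontents

\section{Introduction}

Estimates of the risk of extreme ocean waves start from a random model of the sea, usually a Gaussian one. Linear propagation preserves this model and gives a wave of height $z$ a probability of order $e^{-cz^2}$. In focusing regimes, experiments show high waves much more often. The standard explanation is \emph{nonlinear focusing} through modulational instability, and its basic model is the focusing cubic Schr\"odinger equation (NLS).

Dematteis, Grafke and Vanden-Eijnden \cite{DGV} proposed to study these events by large deviations. Their computations, and the experiments in \cite{DGOV}, suggest that the tails thicken during a transient and then settle. The resulting conjecture, as formulated by Grande \cite[Section 1]{Gr}, is that the initial Gaussian measure converges to a non-Gaussian invariant measure with fat tails. He poses as an open problem to prove such a convergence for \emph{any} nonlinear dispersive PDE. A similar picture underlies the theory of integrable turbulence \cite{Za}.

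We solve this problem for the focusing NLS equation on the circle. Informally (see Theorem \ref{thm:relax}):

\medskip
$\bullet$ \emph{For a Gaussian initial datum of any size with exponentially decaying spectrum, the law of $u(t)$ converges as $t\to\pm\infty$ to an invariant measure $\mu_\infty$, and}
\[
e^{-Cz}\le \mu_\infty\big(|u(x)|\ge z\big)\le e^{-cz}\qquad\text{\emph{for large} } z .
\]

The rigorous theory of rogue wave statistics began with Garrido, Grande, Kurianski and Staffilani \cite{GGKS}, who obtained a Gaussian rate for the weakly nonlinear NLS equation. Rougher data are treated in \cite{FY,LW}, and quasi-periodic data in \cite{XL1,XL2}. Berti, Grande, Maspero and Staffilani \cite{BGMS} proved a Gaussian rate for deep water waves up to the deterministic lifespan. Berforini D'Aquino and Grande \cite{BG} reached all polynomial timescales for KdV, again for small waves. For a resonant model with two excited modes, Grande \cite{Gr} showed that focusing lowers the rate, which however stays quadratic. None of these works concerns the limit $t\to\infty$ of the law.

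Our starting point is the idea of \cite{BGMS} that a tail can be computed without knowing the law of the solution. Conserved amplitudes give the upper bound. For the lower bound one freezes most of the random variables and uses the others to synchronize finitely many nonlinear phases at the given time. Two obstacles arise for large waves.
\begin{itemize}
\item The solution is no longer close to a superposition of Fourier modes. One has to find which phases produce the highest wave, and how high that wave is.
\item In \cite{BGMS} synchronization is controlled by a Lipschitz estimate which deteriorates exponentially in time. We need bounds that survive as $t\to\infty$.
\end{itemize}

\subsection{Main results}

Let $\T=\R/\Z$. The equation
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+2|u|^2u=0,\qquad x\in\T,
\end{equation}
defines a global continuous flow $\Phi^t$ on $H^1=H^1(\T,\mathbb C)$. It conserves the mass $\int|u|^2$ and the energy $\int(|u_x|^2-|u|^4)$.

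\paragraph{Random initial data.} We take
\begin{equation}\label{data}
u_0=\eps\sum_{n\in\Z}c_n\gamma_ne^{2\pi inx},\qquad c_n>0,\qquad \sum_n n^2c_n^2<\infty ,
\end{equation}
where the $\gamma_n$ are independent standard complex Gaussians, $\mathbb E|\gamma_n|^2=1$. We write $\mu_t^\eps$ for the law of $\Phi^tu_0$, and $\sigma^2=\sum c_n^2$. Initially $\Pb(|u_0(x)|\ge z)=\exp(-z^2/\eps^2\sigma^2)$.

\begin{thm}[\bf Relaxation to a fat-tailed equilibrium]\label{thm:relax}
Fix any $\eps>0$.
\begin{itemize}
\item[(i)] There is a $\Phi^t$-invariant probability measure $\mu^\eps_\infty$ on $H^1$ such that
\[
\lim_{t\to\pm\infty}\int F\,d\mu_t^\eps=\int F\,d\mu_\infty^\eps\qquad\text{for every bounded continuous } F:H^1\to\R .
\]
\item[(ii)] Let $c_n=e^{-b|n|}$ with $b>0$. There are $c,C,z_0>0$, depending on $\eps$ and $b$, such that
\begin{equation}\label{tails}
e^{-Cz}\le\mu^\eps_\infty\big(|u(x)|\ge z\big)\le\mu^\eps_\infty\big(\|u\|_{L^\infty}\ge z\big)\le e^{-cz}\qquad\forall z\ge z_0,\ x\in\T .
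\end{equation}
In particular $\mu^\eps_\infty$ is not Gaussian, nor even sub-Gaussian.
\end{itemize}
\end{thm}

For small noise we can identify the exponential rate. Consider the Zakharov--Shabat system
\begin{equation}\label{zs}
\psi_x=U\psi,\qquad U=\begin{pmatrix}-i\lambda&u\\-\bar u&i\lambda\end{pmatrix}.
\end{equation}
By the \emph{eigenvalues} of $u$ we mean the periodic and antiperiodic eigenvalues $\lambda_j$ of \eqref{zs}, repeated according to algebraic multiplicity. Define
\begin{equation}\label{AIJ}
\cA(u):=\sum_{\Im\lambda_j>0}\Im\lambda_j,\qquad I(v):=\sum_n\frac{|\hat v_n|^2}{c_n^2},\qquad J(z):=\inf\{I(v):\cA(v)\ge z\}.
\end{equation}

\begin{thm}[\bf Large deviations at long times]\label{thm:ldp}
Let $z>0$, and let $t_\eps\in\R\cup\{\infty\}$ be any times with $|t_\eps|\to\infty$ as $\eps\to0$. Then
\begin{equation}\label{ldp}
-J(z+)\le\liminf_{\eps\to0}\eps^2\log\mu^\eps_{t_\eps}\big(\|u\|_{L^\infty}\ge z\big)\le\limsup_{\eps\to0}\eps^2\log\mu^\eps_{t_\eps}\big(\|u\|_{L^\infty}\ge z\big)\le-J(z).
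\end{equation}
So the limit exists and equals $-J(z)$ at every continuity point of the nondecreasing function $J$, that is, for all but countably many $z$. Moreover there are $c,C>0$ such that
\begin{equation}\label{Jbounds}
c\min(z,z^2)\le J(z)\le\min\big(z^2/\sigma^2,\,Cz\big)\qquad\forall z>0 .
\end{equation}
\end{thm}

Some remarks are in order.
\begin{enumerate}
\item {\sc The equilibrium.} Almost every datum lies on an invariant torus of infinite dimension, and $\mu^\eps_\infty$ is the average of the Haar measures of these tori, see \eqref{muinf}. The convergence holds without averaging in time.

\item {\sc Timescales.} In Theorem \ref{thm:ldp} the times may diverge arbitrarily slowly or arbitrarily fast. After rescaling, this is the case of \cite{GGKS} with nonlinearity $\eps^\alpha|u|^2u$, $\alpha=1$, and times $\eps^{-\beta}$, for every $\beta>0$. It belongs to the supercritical range left open there.

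\item {\sc Nonlinear focusing.} A constant $a>0$ has the eigenvalues $\pm ia$ and the double eigenvalues $\pm\sqrt{\pi^2n^2-a^2}$, $n\ge1$. Hence
\begin{equation}\label{plane}
\cA(a)=a+2\sum_{1\le n<a/\pi}\sqrt{a^2-\pi^2n^2}\ \ge\ ca^2 .
\end{equation}
Each term of the sum is a modulationally unstable mode. A height of order $a^2$ is thus available at a Gaussian cost of order $a^2$, which explains the linear growth of $J$.

\item {\sc What is not proved.} We give no rate of convergence in Theorem \ref{thm:relax}, and the constants in \eqref{tails} do not match. We do not exclude that $J$ has jumps.
\end{enumerate}

\subsection{Ideas of the proof}

\noindent{\bf Tori and twist.} In place of the approximate normal form of \cite{BGMS} we use the local action-angle variables of Kappeler and Topalov \cite{KT}. We show that no integer combination of the frequencies is locally constant (Proposition \ref{prop:twist}). Near zero this follows from the normal form in \cite{KP}, and we propagate it from chart to chart. Theorem \ref{thm:relax}(i) then follows from phase mixing, a classical mechanism in finite dimension \cite{KoT}. Proving nondegeneracy by continuation from small amplitudes is also classical, see \cite{Ku}.

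\smallskip
\noindent{\bf The highest wave on a torus.} The sum of the Fourier amplitudes, which bounds the crest in \cite{BGMS}, is replaced by $\cA$. For finite-gap solutions, Bertola and Tovbis \cite{BT} and Wright \cite{Wr} proved that $\cA$ is the maximal amplitude. Wright's argument studies critical points of the amplitude along the commuting flows. We follow this idea, but use only finitely many flows and only approximate maxima. The Hessian is then close to a Cauchy matrix, and its sign forces the amplitude to be large. The argument applies to $H^1$ potentials, and it also bounds from below the Haar measure of the high waves (Proposition \ref{prop:sync}). This bound produces the fat tail.

\smallskip
\noindent{\bf Phase synchronization.} As in \cite{BGMS}, we freeze the high modes, steer the nonlinear phases with the low modes, and factorize the probability by independence. There, a random Brouwer fixed point provides one synchronized configuration, with an exponentially small neighborhood. Here the twist provides a set of synchronized configurations whose volume does not shrink as $|t|\to\infty$.

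\paragraph{Organization of the paper.} Part \ref{partI} treats the tori and the waves they carry. Part \ref{partII} proves Theorem \ref{thm:relax}(i), Theorem \ref{thm:ldp} and Theorem \ref{thm:relax}(ii), in this order. Appendix \ref{app} contains a connectedness lemma.

\paragraph{Notation.} We set $\|u\|_{H^1}^2=\|u\|_{L^2}^2+\|u_x\|_{L^2}^2$, and $h^1$ is the corresponding space of sequences. The group $\mathbb G=(\R/2\pi\Z)^\Z$ has the product topology. Its characters are $e^{ik\cdot\theta}$, where $k$ always denotes a finitely supported integer sequence. We put $\sigma_3=\mathrm{diag}(1,-1)$. Fernique's theorem and the large deviation principle for Gaussian measures can be found in \cite{Bo}.

\part{Deterministic focusing NLS}\label{partI}

\section{Invariant tori}

\paragraph{The monodromy matrix.} Let $Y(x,\lambda)$ solve \eqref{zs} with $Y(0,\lambda)=\Id$, and let $M(\lambda)=Y(1,\lambda)$. The off-diagonal part of $U$ is skew-Hermitian. Therefore $M(\lambda)\in SU(2)$ for real $\lambda$, and
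\begin{equation}\label{Mbound}
\|M(\lambda)\|,\ \|\partial_\lambda M(\lambda)\|\le e^{|\Im\lambda|}\qquad\text{for every potential } u .
\end{equation}
We write
\begin{equation}\label{xi}
M=\Delta\,\Id+\xi,\qquad \xi=\begin{pmatrix}-if&g+ih\\-g+ih&if\end{pmatrix},\qquad R:=1-\Delta^2=\det\xi=f^2+g^2+h^2 .
\end{equation}
The functions $\Delta,f,g,h$ are entire in $\lambda$, real on the real axis, and real analytic in $u$.

We recall some standard facts \cite{GK,KT}. The eigenvalues are the zeros of $R$, with the same multiplicities, and satisfy $|\Im\lambda_j|\le\|u\|_{L^\infty}$. They determine $\Delta$, which in turn determines the mass. The function $\Delta$ is invariant under $\Phi^t$, under translations and under $u\mapsto e^{i\alpha}u$. Duhamel's formula gives, as $y\to+\infty$,
\begin{equation}\label{asym}
f(iy)\sim\frac i2e^y,\qquad \frac{g(iy)}{f(iy)}=\frac{\Re u(0)}{iy}+o\Big(\frac1y\Big),\qquad\frac{h(iy)}{f(iy)}=\frac{\Im u(0)}{iy}+o\Big(\frac1y\Big).
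\end{equation}

Suppose that $w$ has the same mass $N$ and the same energy as $u$. Then $\|w_x\|_{L^2}^2\le\|u_x\|_{L^2}^2+N\|w\|_{L^\infty}^2$ and $\|w\|_{L^\infty}^2\le N+2\sqrt N\|w_x\|_{L^2}$. Hence
\begin{equation}\label{energy}
\|w\|_{L^\infty}\le2\|u\|_{L^2}^2+2\|u\|_{H^1},
\end{equation}
and $\|w\|_{H^1}$ is bounded in terms of $\|u\|_{H^1}$.

\paragraph{Action-angle variables.} Let $\cS\subset H^1$ be the set of potentials all of whose eigenvalues are simple. Let $T(u)$ be the connected component containing $u$ of the set of $L^2$ potentials with the same eigenvalues as $u$. The following theorem collects the results that we take from the literature.

\begin{thm}[\bf Local Birkhoff coordinates]\label{thm:KT}
\ \begin{itemize}
\item[(i)] \cite[Theorems 1.1, 1.2 and Corollary 1.1]{KT} The set $\cS$ is dense in $H^1$. Each point of $\cS$ lies in a connected open set $W\subset H^1$, called a \emph{chart}, which carries a canonical real analytic diffeomorphism $\Psi=(\zeta_n)_{n\in\Z}$ onto an open subset of $h^1$ with the following properties. For $u\in W$ one has $T(u)\subset W$ and
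\[
T(u)=\{\Theta(\theta,u):\theta\in\mathbb G\},\qquad\Theta(\theta,u):=\Psi^{-1}\big((e^{-i\theta_n}\zeta_n(u))_{n}\big).
\]
The energy is constant on $T(u)$, and $\Phi^tu=\Theta(t\omega(u),u)$. The frequencies $\omega_n$ are real analytic on $W$ and constant on each torus.
\item[(ii)] \cite{KLTZ} There is such a chart $W_0$ containing $0$. On it $\Psi(0)=0$ and
\begin{equation}\label{freq}
\omega_n=4\pi^2n^2-4\sum_j|\zeta_j|^2+2|\zeta_n|^2+O(\|\zeta\|_{h^1}^3).
\end{equation}
\item[(iii)] \cite{KLT} The potentials whose non-real eigenvalues are simple and whose real eigenvalues are double form an open, path connected subset of $L^2$.
\end{itemize}
\end{thm}

Our charts are the connected components of the intersections with $H^1$ of the neighborhoods in \cite{KT,KLTZ}. Formula \eqref{freq} is the fourth order Birkhoff normal form of \cite{KP}: in $W_0$ the quartic part of the energy is the average of $-\int|u|^4$ over the Fourier phases, namely $-2(\sum|\zeta_j|^2)^2+\sum|\zeta_j|^4$.

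The map $\Theta:\mathbb G\times W\to H^1$ is continuous. We denote by $\fm_u$ the image of the Haar measure of $\mathbb G$ under $\Theta(\cdot,u)$, and we fix a countable family of charts covering $\cS$.

\begin{lem}[\bf Null sets]\label{lem:null}
Let $\nu$ be the law of $v+\sum c_n'\gamma_ne^{2\pi inx}$, where $v\in H^1$, $c_n'>0$ and $\sum n^2c_n'^2<\infty$. Let $F$ be real analytic on a connected open set $W\subset H^1$.
\begin{itemize}
\item[(a)] If $F\not\equiv0$, then $\nu(F=0)=0$.
\item[(b)] If $F$ is real valued and not constant, then $dF\neq0$ $\nu$-a.e.\ on $W$, and the image of $\nu|_W$ under $F$ is absolutely continuous.
\item[(c)] $\nu(\cS)=1$.
\end{itemize}
\end{lem}

\begin{proof}
We differentiate along the real and imaginary parts of the Fourier coefficients. These coordinates are independent and have densities. At a zero of $F\not\equiv0$ some partial derivative does not vanish. So $\{F=0\}$ is covered by countably many sets $\{\partial^\alpha F=0,\ \partial_e\partial^\alpha F\ne0\}$. Each of them meets every line of direction $e$ in a countable set, and Fubini's theorem gives (a).

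In (b), the first claim follows from (a). If $Z\subset\R$ is a null Borel set, then $\{F\in Z,\ \partial_eF\neq0\}$ is null on every line of direction $e$. This gives the second claim.

For (c), fix $r>0$ and $u_*\in H^1$. Choose $r'>r$ such that $u_*$ has no eigenvalue of modulus $r'$. For $u$ in a ball around $u_*$, the eigenvalues in $|\lambda|<r'$ are the roots of a monic polynomial whose coefficients are analytic in $u$. Its discriminant does not vanish identically, because $\cS$ is dense. Apply (a), cover $H^1$ by countably many such balls, and let $r\to\infty$.
\end{proof}

\begin{prop}[\bf Twist]\label{prop:twist}
On every chart, $k\cdot\omega$ is non-constant for every $k\ne0$.
\end{prop}

\begin{proof}
Call a chart \emph{good} if it has this property. On $W_0$ the quadratic part of $k\cdot\omega$ is $\sum_j(2k_j-4\sum_nk_n)|\zeta_j|^2$. Suppose it vanishes. Taking $j$ outside the support of $k$ gives $\sum k_n=0$, and then $k=0$. So $W_0$ is good.

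Now let two charts $W,W'$ intersect, and suppose that $k\cdot\omega\equiv c$ on $W$ for some $k\neq0$. Fix a measure $\nu$ as in Lemma \ref{lem:null}. For $\nu$-a.e.\ $u\in W\cap W'$ all the $\zeta_n(u)$ are nonzero. Then $\chi=\prod(\zeta_n/|\zeta_n|)^{k_n}$ is a non-constant continuous function on $T(u)$, and $\chi\circ\Phi^t=e^{-ict}\chi$.

The set $T(u)$ does not depend on the chart. So we can expand $\theta\mapsto\chi(\Theta'(\theta,u))$ in Fourier series, using the angles of $W'$. Some coefficient with index $k'\neq0$ is nonzero, and this index satisfies $k'\cdot\omega'(u)=-c$. There are countably many $k'$, and $\nu(W\cap W')>0$. Hence one of these equations holds on a set of positive measure, and by Lemma \ref{lem:null}(a) it holds on all of $W'$.

Thus the union of the good charts and the union of the other charts are disjoint open sets. They cover $\cS$, which is connected by Lemma \ref{lem:conn}. Since every chart meets $\cS$, all charts are good.
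\end{proof}

By Lemma \ref{lem:null}, the frequencies of almost every $u$ are therefore rationally independent. For such $u$, the measure $\fm_u$ is the only invariant probability measure on $T(u)$, so it does not depend on the chart.

\section{The highest wave on a torus}

\begin{lem}[\bf Amplitude bound]\label{lem:upper}
For every $u\in H^1$ one has $\|u\|_{L^\infty}\le\cA(u)$.
\end{lem}

\begin{proof}
By the symmetries of $\Delta$ it suffices to bound $\Re u(0)$. Let $E=f+ig$. On the real axis $|E|^2\le R\le1$.

An entire function $F\not\equiv0$ of exponential type which is bounded on $\R$ has the Nevanlinna representation \cite{Le}
\[
\log|F(iy)|=\tau_Fy+\frac y\pi\int_\R\frac{\log|F(x)|}{x^2+y^2}\,dx+\log|B_F(iy)|,\qquad y>0 .
\]
Here $\tau_F=\limsup_{y\to\infty}y^{-1}\log|F(iy)|$, and $B_F$ is the Blaschke product of the zeros of $F$ in the upper half plane. We apply this to $E^2$ and to $R$. By \eqref{asym}, both have $\tau_F=2$. Since $|B_{E^2}|\le1$,
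\[
\log\Big|\frac{E(iy)^2}{R(iy)}\Big|\le-\log|B_R(iy)|=\frac12\sum_{\Im\lambda_j>0}\log\Big(1+\frac{4y\Im\lambda_j}{|iy-\lambda_j|^2}\Big)\le\frac{2y\,\cA(u)}{(y-\|u\|_{L^\infty})^2}
\]
for large $y$. By \eqref{asym} the left side equals $2\Re u(0)/y+o(1/y)$. Multiply by $y$ and let $y\to\infty$.
\end{proof}

To show that this bound is attained we use the Hamiltonian flows of the discriminant, as in \cite{LM}. Define complex vector fields $D_\lambda$, $\lambda\in\mathbb C$, by
\[
D_\lambda w(x)=2i(g+ih)(\lambda;w(\cdot+x)),\qquad D_\lambda\bar w(x)=-2i(g-ih)(\lambda;w(\cdot+x)).
\]
They satisfy $\overline{D_\lambda}=D_{\bar\lambda}$. Let $D_\infty$ be the real vector field $D_\infty w=iw$. We set
\[
X(w):=\Re w(0),\qquad K(\lambda',\lambda):=\frac{g(\lambda')f(\lambda)-f(\lambda')g(\lambda)}{\lambda-\lambda'} .
\]

\begin{lem}[\bf Commuting flows]\label{lem:flows}
Let $u$ belong to a chart. The fields $D_\infty$, $\Re D_\lambda$, $\Im D_\lambda$ generate commuting flows on $T(u)$, which preserve $\fm_u$. Moreover
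\begin{equation}\label{derivs}
D_\lambda X=-2h(\lambda),\qquad D_\infty^2X=-X,\qquad D_\infty D_\lambda X=-2g(\lambda),\qquad D_{\lambda'}D_\lambda X=-4K(\lambda',\lambda).
\end{equation}
\end{lem}

\begin{proof}
Let $\xi(x,\lambda)$ be the matrix \eqref{xi} of the potential $w(\cdot+x)$. It satisfies $\xi_x=[U,\xi]$, and $\delta\Delta=\frac12\int_0^1\operatorname{tr}(\xi\,\delta U)\,dx$. So $D_\lambda$ is the Hamiltonian field of $4\Delta(\lambda)$, while $D_\infty$ is that of minus the mass. These Hamiltonians are constant on the tori and $\Psi$ is canonical. Hence the flows act on $T(u)$ by translations of $\theta$.

The matrix $V=\xi(x,\lambda')/(\lambda-\lambda')$ satisfies
\[
V_x-[U(\lambda),V]=i[\sigma_3,\xi(x,\lambda')]=D_{\lambda'}U .
\]
This zero curvature relation gives $D_{\lambda'}\xi(\lambda)=[\xi(\lambda'),\xi(\lambda)]/(\lambda-\lambda')$. The sum of the off-diagonal entries of this identity reads $D_{\lambda'}h(\lambda)=2K(\lambda',\lambda)$. Also $D_\infty(g\pm ih)=\pm i(g\pm ih)$, so $D_\infty h=g$. Finally $D_\lambda X=-2h(\lambda)$ by definition, and \eqref{derivs} follows.
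\end{proof}

Given distinct points $\lambda_1,\dots,\lambda_m$ of the upper half plane, define $d_1,\dots,d_m$ by
\begin{equation}\label{dj}
\prod_{l=1}^m\frac{s-\bar\lambda_l}{s-\lambda_l}=1+\sum_{j=1}^m\frac{2i\,d_j}{\lambda_j-s},\qquad\text{so that}\qquad|d_j|=\frac{\prod_l|\lambda_j-\bar\lambda_l|}{2\prod_{l\ne j}|\lambda_j-\lambda_l|}.
\end{equation}
Let $\Lambda=\sum_{j\le m}\Im\lambda_j$. Evaluating at $s=\bar\lambda_l$ and expanding at $s=\infty$, we find
\begin{equation}\label{did}
\sum_j\frac{2i\,d_j}{\lambda_j-\bar\lambda_l}=-1,\qquad\sum_jd_j=-\Lambda .
\end{equation}

\begin{prop}[\bf Measure of the synchronized waves]\label{prop:sync}
There is an absolute constant $C_0$ with the following property. Let $u\in\cS$, and let $\lambda_1,\dots,\lambda_m$ be distinct eigenvalues of $u$ in the upper half plane. Let $B\ge2$ be an upper bound for
\[
m,\qquad\max_{w\in T(u)}\|w\|_{L^\infty},\qquad e^{\Im\lambda_j},\qquad\frac1{\Im\lambda_j},\qquad|d_j|,\qquad\frac1{|R'(\lambda_j)|}\qquad(1\le j\le m).
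\]
Then
\[
\fm_u\big(\{w:\ X(w)\ge\Lambda-B^{-1}\}\big)\ge B^{-C_0m}.
\]
\end{prop}

\begin{proof}
Let $G^\tau$, $\tau\in\R^{2m+1}$, be the joint flow of $D_\infty$, $\Re D_{\lambda_j}$ and $\Im D_{\lambda_j}$, $1\le j\le m$. Fix $w\in T(u)$ and put $\varphi(\tau)=X(G^\tau w)$. By \eqref{Mbound}, the functions $f,g,h$ and their first derivatives are bounded by $B$ at each $\lambda_j$. Hence $|\varphi|\le B$ and $|\nabla\varphi|\le3B^2$. Let $\rho=B^{-L}$, where $L$ is a large absolute constant. The constants $C$ below are absolute and independent of $L$.

\smallskip
{\sc First step: an approximate maximum.} Let $\tau_*$ maximize $\varphi(\tau)-\rho|\tau|^2$. Then
\begin{equation}\label{amax}
|\tau_*|\le(2B/\rho)^{1/2},\qquad|\nabla\varphi(\tau_*)|\le2(2B\rho)^{1/2},\qquad\nabla^2\varphi(\tau_*)\le2\rho\,\Id .
\end{equation}
Write $f_j,g_j,h_j$ for the values at $\lambda_j$ of the functions associated with $G^{\tau_*}w$. By \eqref{derivs} and \eqref{amax}, $|h_j|^2\le2B\rho$. Since $R(\lambda_j)=0$, we get
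\[
|f_j-ig_j|\,|f_j+ig_j|\le2B\rho .
\]
From $R'=2(ff'+gg'+hh')$ we also get $|f_j|+|g_j|+|h_j|\ge\frac12B^{-2}$. For $L$ large, one of the two factors above is therefore at least $\frac18B^{-2}$. Thus there are signs $\epsilon_j=\pm1$ such that
\[
f_j=i\epsilon_jg_j+O(B^C\rho),\qquad|g_j|\ge B^{-C}.
\]
Substituting in the definition of $K$,
\begin{equation}\label{cauchy}
K(\lambda_j,\bar\lambda_l)=g_j\bar g_l\,\frac{i(\epsilon_j+\epsilon_l)}{\lambda_j-\bar\lambda_l}+O(B^C\rho).
\end{equation}

{\sc Second step: the second order condition.} For $Z=\alpha_0D_\infty+\sum\alpha_jD_{\lambda_j}$ we have $Z\bar ZX=(\Re Z)^2X+(\Im Z)^2X$. So \eqref{derivs} and \eqref{amax} give, for all complex $\alpha_0,\dots,\alpha_m$,
\begin{equation}\label{pick}
\varphi(\tau_*)|\alpha_0|^2+4\Re\Big(\bar\alpha_0\sum_{j\ge1}\alpha_jg_j\Big)+4\sum_{j,l\ge1}\alpha_j\bar\alpha_lK(\lambda_j,\bar\lambda_l)\ge-4\rho\sum_{j\ge0}|\alpha_j|^2 .
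\end{equation}
Keeping a single $\alpha_j$ with $j\ge1$ gives $\epsilon_j|g_j|^2/\Im\lambda_j\ge-B^C\rho$. Since $|g_j|^2/\Im\lambda_j\ge B^{-C}$, every $\epsilon_j$ equals $1$ when $L$ is large.

Now take $\alpha_0=1$ and $\alpha_j=d_j/(2g_j)$, which is $O(B^C)$. By \eqref{cauchy} and \eqref{pick},
\[
\varphi(\tau_*)+2\Re\sum_jd_j+\sum_{j,l}\frac{2i\,d_j\bar d_l}{\lambda_j-\bar\lambda_l}\ge-B^C\rho .
\]
By \eqref{did} the left side equals $\varphi(\tau_*)-2\Lambda+\Lambda$. We fix $L$ so large that $\varphi(\tau_*)\ge\Lambda-\frac12B^{-1}$.

\smallskip
{\sc Third step: averaging.} The gradient bound shows that $\varphi\ge\Lambda-B^{-1}$ on the ball of radius $r=\frac16B^{-3}$ around $\tau_*$. This ball lies in $\{|\tau|\le r_1\}$, where $r_1=(2B/\rho)^{1/2}+1$. So for every $w\in T(u)$, the inequality $X(G^\tau w)\ge\Lambda-B^{-1}$ holds on a fraction at least $(r/r_1)^{2m+1}\ge B^{-C_0m}$ of $\{|\tau|\le r_1\}$. Integrate in $w$ and use that each $G^\tau$ preserves $\fm_u$.
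\end{proof}

\begin{thm}[\bf Maximal amplitude]\label{thm:amp}
For $u\in\cS$,
\[
\max_{w\in T(u)}X(w)=\max_{w\in T(u)}\|w\|_{L^\infty}=\cA(u).
\]
The functional $\cA$ is continuous on $H^1$, and $\cA(u)\le2\|u\|_{L^2}^2+2\|u\|_{H^1}$.
\end{thm}

\begin{proof}
Lemma \ref{lem:upper} bounds both maxima by $\cA(u)$. For any finite family of eigenvalues in the upper half plane, Proposition \ref{prop:sync} applies with all large $B$. This gives the reverse inequality.

By Hurwitz's theorem $\cA$ is lower semicontinuous. The stated bound holds on $\cS$ by \eqref{energy}, and hence everywhere by density.

It remains to prove upper semicontinuity. Let $u_j\to u$ in $H^1$ with $\cA(u_j)\to\ell$. By density and lower semicontinuity, we may replace $u_j$ by nearby points of $\cS$ without decreasing $\ell$. Choose $w_j\in T(u_j)$ with $X(w_j)=\cA(u_j)$. The $w_j$ are bounded in $H^1$, so a subsequence converges uniformly to some $w\in H^1$. Then $w$ and $u$ have the same function $\Delta$. By Lemma \ref{lem:upper}, $\ell\le X(w)\le\cA(w)=\cA(u)$.
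\end{proof}

\part{Probabilistic formation of rogue waves}\label{partII}

\section{Convergence to equilibrium}

Since $\mu_0^\eps(\cS)=1$, we can define
\begin{equation}\label{muinf}
\mu^\eps_\infty:=\int\fm_u\,d\mu_0^\eps(u).
\end{equation}
This measure is invariant, because each $\fm_u$ is.

\begin{proof}[Proof of Theorem \ref{thm:relax}(i)]
Split $\mu_0^\eps$ into countably many pieces, each the restriction of $\mu_0^\eps$ to a Borel subset of a chart. By dominated convergence it suffices to treat one piece $\nu$, carried by a chart $W$.

The map $u\mapsto F(\Theta(\cdot,u))$ is bounded and continuous from $W$ into the separable space $C(\mathbb G)$. Given $\delta>0$, there is therefore a finite sum $p(\theta,u)=\sum_ka_k(u)e^{ik\cdot\theta}$, with bounded measurable coefficients, such that
\[
\int\sup_\theta|F(\Theta(\theta,u))-p(\theta,u)|\,d\nu(u)<\delta .
\]
Evaluating at $\theta=t\omega(u)$ on the one hand, and averaging in $\theta$ on the other, we obtain
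\[
\Big|\int F(\Phi^tu)\,d\nu-\iint F\,d\fm_u\,d\nu\Big|\le2\delta+\sum_{k\ne0}\Big|\int a_k(u)e^{itk\cdot\omega(u)}\,d\nu\Big| .
\]
By Proposition \ref{prop:twist} and Lemma \ref{lem:null}(b), the image of $a_k\nu$ under $k\cdot\omega$ has an integrable density when $k\neq0$. By the Riemann--Lebesgue lemma, each term of the finite sum tends to zero as $t\to\pm\infty$.
\end{proof}

\section{Rogue waves on long timescales}

In this section we prove Theorem \ref{thm:ldp}. The measures $\mu_0^\eps$ satisfy a large deviation principle on $H^1$ with speed $\eps^{-2}$ and rate $I$.

\subsection{The upper bound}

By Lemma \ref{lem:upper} and the conservation of $\cA$,
\begin{equation}\label{dom}
\mu_t^\eps\big(\|u\|_{L^\infty}\ge z\big)\le\mu_0^\eps(\cA\ge z)\qquad\forall t\in\R\cup\{\infty\}.
\end{equation}
The set $\{\cA\ge z\}$ is closed by Theorem \ref{thm:amp}. This proves the last inequality in \eqref{ldp}.

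Next we prove \eqref{Jbounds}. Since $\|v\|_{H^1}^2\le CI(v)$, Theorem \ref{thm:amp} gives $\cA\le C(I+\sqrt I)$, and the lower bound follows. The function with $\hat v_n=zc_n^2/\sigma^2$ has $v(0)=z$ and $I(v)=z^2/\sigma^2$, so $J(z)\le z^2/\sigma^2$ by Lemma \ref{lem:upper}. Finally $J(z)\le Cz$, by \eqref{plane} and $I(a)=a^2/c_0^2$.

\subsection{The lower bound}

Note that $J(z+)=\inf\{I(v):\cA(v)>z\}$. Fix $v_0$ with $\cA(v_0)>z$ and $I(v_0)<\infty$, and let $\delta>0$.

\smallskip
{\sc First step: a generic torus.} Consider
\[
v=v_0+j^{-1}\sum_n2^{-|n|}c_n\gamma_ne^{2\pi inx},\qquad j\in\mathbb N .
\]
Almost surely $v\to v_0$ in $H^1$ and $I(v)\to I(v_0)$ as $j\to\infty$. By Lemma \ref{lem:null}, Proposition \ref{prop:twist} and the continuity of $\cA$, we can therefore choose a point $v\in\cS$ and a chart $W\ni v$ such that
\[
\cA(v)>z,\qquad I(v)<I(v_0)+\delta,\qquad d(k\cdot\omega)(v)\ne0\quad\forall k\ne0 .
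\]

{\sc Second step: the phases to be synchronized.} By Theorem \ref{thm:amp} there is $\theta^*\in\mathbb G$ with $\|\Theta(\theta^*,v)\|_{L^\infty}>z$. By continuity, $\|\Theta(\theta,u)\|_{L^\infty}>z$ for all $u$ in a neighborhood of $v$ and all $\theta$ in a neighborhood $\mathcal O$ of $\theta^*$. We may take $\mathcal O$ to constrain only finitely many angles.

Choose a real trigonometric polynomial $p=\sum p_ke^{ik\cdot\theta}$ with $p\le\mathbf 1_{\mathcal O}$ and $p_0>0$. For $u$ near $v$ and all $t\in\R$,
\begin{equation}\label{minor}
\mathbf 1\{\|\Phi^tu\|_{L^\infty}>z\}\ge p(t\omega(u)).
\end{equation}

{\sc Third step: partial randomization.} Let $E$ be the span of the Fourier modes $|n|\le N$, and write $u=u_E+u_\perp$. Take $N$ so large that, for each of the finitely many $k\ne0$ with $p_k\ne0$, some $e_k\in E$ satisfies $\partial_{e_k}(k\cdot\omega)(v)\ne0$.

Choose $r>0$ so small that the following hold on the set
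\[
\{\|u_E-v_E\|_{H^1}<r,\ \ \|u_\perp-v_\perp\|_{H^1}<r\}.
\]
First, \eqref{minor} is valid. Second, each $|\partial_{e_k}(k\cdot\omega)|$ is bounded below and each $\partial_{e_k}^2(k\cdot\omega)$ is bounded. Third, $I(u_E)\le I(v_E)+\delta$.

Let $\chi\not\equiv0$ be a smooth function on $E$, with $0\le\chi\le1$ and compact support in $\{\|u_E-v_E\|_{H^1}<r\}$. One integration by parts in the direction $e_k$ gives
\[
\int_Ee^{itk\cdot\omega(u_E+u_\perp)}\chi(u_E)\,du_E=O(|t|^{-1}),
\]
uniformly for $\|u_\perp-v_\perp\|_{H^1}<r$. By \eqref{minor} there are $t_0,c_*>0$, independent of $\eps$ and $u_\perp$, such that
\begin{equation}\label{fibre}
\operatorname{Leb}\big\{u_E:\ \|u_E-v_E\|_{H^1}<r,\ \|\Phi^t(u_E+u_\perp)\|_{L^\infty}>z\big\}\ge c_*\qquad\forall|t|\ge t_0 .
\end{equation}

{\sc Fourth step: factorization.} Under $\mu_0^\eps$ the variables $u_E$ and $u_\perp$ are independent. For small $\eps$ the density of $u_E$ is at least $e^{-I(u_E)/\eps^2}$. Conditioning on $u_\perp$ and using \eqref{fibre}, we get
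\[
\mu_t^\eps\big(\|u\|_{L^\infty}\ge z\big)\ge c_*\,e^{-(I(v_E)+\delta)/\eps^2}\,\mu_0^\eps\big(\|u_\perp-v_\perp\|_{H^1}<r\big)\qquad\forall|t|\ge t_0 .
\]
The event on the left is closed, so by Theorem \ref{thm:relax}(i) the same inequality holds for $t=\infty$. The last factor is at least $\exp(-(I(v_\perp)+o(1))/\eps^2)$. Since $I(v_E)+I(v_\perp)=I(v)$, the lower limit in \eqref{ldp} is at least $-I(v_0)-2\delta$. Let $\delta\to0$ and optimize in $v_0$. \qed

\section{Tails of the equilibrium}

We now prove Theorem \ref{thm:relax}(ii), with $\eps$ fixed and $c_n=e^{-b|n|}$. The last inequality in \eqref{tails} follows from \eqref{dom}, the bound on $\cA$ in Theorem \ref{thm:amp}, and Fernique's theorem. The measures $\mu^\eps_t$ are translation invariant, hence so is $\mu_\infty^\eps$. It therefore suffices to prove the first inequality at $x=0$.

We use data close to a large constant $a$. Let
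\[
m=\Big\lfloor\frac a{4\pi}\Big\rfloor,\qquad\rho=e^{-C_1a},\qquad v_a=a+\rho\sum_{n=m+1}^{2m}\cos(2\pi nx),\qquad\mathcal B_a=\{\|u-v_a\|_{H^1}\le\rho^2\},
\]
where $C_1\ge b$ is a large constant. For $m<n\le2m$ put $\kappa_n=\pi n$ and $\nu_n=\sqrt{a^2-\kappa_n^2}$. Then $\kappa_n\le a/2$ and $\nu_n\ge\sqrt3\,a/2$. The constant $a$ has a double eigenvalue at $i\nu_n$, and the cosines are there to split it.

\begin{lem}[\bf Splitting of the unstable modes]\label{lem:split}
If $C_1$ and $a$ are large, every $u\in\mathcal B_a$ has eigenvalues $\lambda_n$, $m<n\le2m$, with $|\lambda_n-i\nu_n|\le\rho$ and $|R'(\lambda_n)|\ge\rho$.
\end{lem}

\begin{proof}
Fix $n$, write $\kappa=\kappa_n$ and $\nu=\nu_n$, and let $\lambda=i\nu+s$ with $|s|\le2\rho$. In this proof $C$ is absolute. Set
\[
P=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad Q=\frac{\nu\sigma_3+aP}{\kappa},\qquad\text{so that}\quad Q^2=-\Id .
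\]
Then $U=\kappa Q+U_1+O(\rho^2)$, where $U_1=-is\sigma_3+(v_a-a)P$. Also $e^{\kappa Q}=(-1)^n\Id$. Duhamel's formula gives
\[
(-1)^nM=\Id+\int_0^1e^{-\kappa xQ}U_1(x)e^{\kappa xQ}\,dx+O(e^{Ca}\rho^2).
\]

On traceless matrices use the bilinear form $\langle A,A'\rangle=-\frac12\operatorname{tr}(AA')$, for which $\langle A,A\rangle=\det A$. Split $A=A_\parallel+A_\perp$ with $A_\parallel=\langle A,Q\rangle Q$. The matrix $A_\perp$ anticommutes with $Q$, so
\[
e^{-\kappa xQ}Ae^{\kappa xQ}=A_\parallel+A_\perp\big(\cos(2\pi nx)+Q\sin(2\pi nx)\big).
\]
Integrating in $x$, we obtain
\[
(-1)^n\xi=-is(\sigma_3)_\parallel+\tfrac\rho2P_\perp+O(e^{Ca}\rho^2).
\]
Now $\langle\sigma_3,Q\rangle=-\nu/\kappa$ and $\langle P_\perp,P_\perp\rangle=1-a^2/\kappa^2=-\nu^2/\kappa^2$. Therefore
\[
R(i\nu+s)=\det\xi=-\frac{\nu^2}{\kappa^2}\Big(s^2+\frac{\rho^2}4\Big)+O(e^{Ca}\rho^3),\qquad\text{where}\quad\frac{\nu^2}{\kappa^2}\ge3 .
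\]
Take $C_1>C$. Rouch\'e's theorem gives a zero in the disc $|s-i\rho/2|<\rho/4$. On this disc Cauchy's estimate gives $|R'|\ge\frac32\rho-O(e^{Ca}\rho^2)\ge\rho$.
\end{proof}

From now on the constants may depend on $\eps$ and $b$.

\begin{lem}[\bf Cost of the initial data]\label{lem:ball}
For large $a$ one has $\mu_0^\eps(\mathcal B_a)\ge e^{-Ca^2}$.
\end{lem}

\begin{proof}
Let $N=\lceil C_2a\rceil$. If $C_2$ is large, Markov's inequality shows that the modes $|n|>N$ have $H^1$ norm at most $\rho^2/2$ with probability at least $1/2$. It is then enough to require
\[
|\eps c_n\gamma_n-\widehat{v_a}(n)|\le r:=c\rho^2N^{-2}\qquad\forall|n|\le N,
\]
with $c$ small. For $n\neq0$ we have $|\widehat{v_a}(n)|\le c_n\le1$, because $C_1\ge b$ and $2m\le a$. So each of these events has probability at least $c'r^2\ge e^{-Ca}$. For $n=0$ the probability is at least $e^{-Ca^2}$. There are $O(a)$ events in all, and they are independent.
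\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:relax}(ii)]
Let $u\in\mathcal B_a\cap\cS$. We apply Proposition \ref{prop:sync} to the $m$ eigenvalues given by Lemma \ref{lem:split}. For $m<n,l\le2m$,
\[
|\nu_n-\nu_l|=\frac{\pi^2|n^2-l^2|}{\nu_n+\nu_l}\ge\frac{\pi^2m}a|n-l| .
\]
Hence $|\lambda_n-\lambda_l|\ge c|n-l|$, while $|\lambda_n-\bar\lambda_l|\le3a$. By \eqref{dj},
\[
|d_n|\le\frac{(3a)^m}{c^{m-1}(n-m-1)!\,(2m-n)!}\le\frac{(Ca)^m}{(m-1)!}\le e^{Ca}.
\]
By \eqref{energy}, $\|w\|_{L^\infty}\le Ca^2$ on $T(u)$. Moreover $1\le\Im\lambda_n\le a+1$ and $|R'(\lambda_n)|\ge e^{-C_1a}$. So we may take $B=e^{Ca}$. Since $\Lambda-B^{-1}\ge ma/2$, Proposition \ref{prop:sync} gives
\[
\fm_u\big(X\ge ma/2\big)\ge B^{-C_0m}\ge e^{-Ca^2}.
\]
By \eqref{muinf} and Lemma \ref{lem:ball},
\[
\mu_\infty^\eps\big(|u(0)|\ge ma/2\big)\ge e^{-Ca^2}.
\]
For large $z$ choose $a=6\sqrt z$. Then $ma/2\ge z$, and the first inequality in \eqref{tails} follows.
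\end{proof}

\appendix
\section{Potentials with simple spectrum}\label{app}

\begin{lem}\label{lem:conn}
The set $\cS$ is path connected in $H^1$.
\end{lem}

\begin{proof}
Let $\cS'$ be the intersection with $H^1$ of the set in Theorem \ref{thm:KT}(iii). A real number $\lambda$ is an eigenvalue exactly when $M(\lambda)=\pm\Id$. Such an eigenvalue is never simple, because $R\ge0$ on $\R$. So $\cS$ consists of the elements of $\cS'$ without real eigenvalues.

We first claim that, for real $\lambda$, the map $u\mapsto M(\lambda;u)\in SU(2)$ is a submersion at every $u\ne0$. Indeed $M^{-1}\delta M=\int_0^1Y^{-1}\delta U\,Y\,dx$. Suppose that $A\in\mathfrak{su}(2)$ is orthogonal to all these matrices. Then $Y(x)AY(x)^{-1}$ is diagonal for every $x$. Its norm is constant, so it equals a fixed multiple of $i\sigma_3$. Differentiating in $x$ shows that $A=0$ or $u\equiv0$, which proves the claim.

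Take two points of $\cS$. By Theorem \ref{thm:KT}(iii) and the density of $H^1$ in $L^2$, they are joined by a smooth path $\beta:[0,1]\to\cS'\setminus\{0\}$. For $v$ in a small ball of $H^1$, the path $\beta_v(\tau)=\beta(\tau)+\tau(1-\tau)v$ stays in $\cS'\setminus\{0\}$. Let $\mathcal G_n$ be the set of those $v$ for which
\[
M(\lambda;\beta_v(\tau))\ne\pm\Id\qquad\forall(\lambda,\tau)\in[-n,n]\times[0,1].
\]
This set is open by compactness.

It is also dense. Given $v$, the pairs $(\lambda,\tau)$ violating the condition form a compact subset of $[-n,n]\times(0,1)$. By the claim, there is a finite dimensional subspace $F\subset H^1$ such that $(\lambda,\tau,v')\mapsto M(\lambda;\beta_{v+v'}(\tau))$ is a submersion for $(\lambda,\tau)$ near this compact set and small $v'\in F$. Since $SU(2)$ has dimension three, the preimage of $\pm\Id$ has dimension $\dim F-1$. Its projection to $F$ is a null set, so $v+v'\in\mathcal G_n$ for almost every small $v'$.

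By Baire's theorem some $v$ belongs to every $\mathcal G_n$. The path $\beta_v$ then lies in $\cS$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize
\bibitem{BG} R. Berforini D'Aquino, R. Grande, \emph{Almost global large deviations principle for the KdV equation}, arXiv:2605.00484.
\bibitem{BGMS} M. Berti, R. Grande, A. Maspero, G. Staffilani, \emph{Rogue waves and large deviations for 2D pure gravity deep water waves}, arXiv preprint, October 2025.
\bibitem{BT} M. Bertola, A. Tovbis, \emph{Maximal amplitudes of finite-gap solutions for the focusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 354 (2017); arXiv:1601.00875.
\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem{DGOV} G. Dematteis, T. Grafke, M. Onorato, E. Vanden-Eijnden, \emph{Experimental evidence of hydrodynamic instantons: the universal route to rogue waves}, Phys. Rev. X 9 (2019).
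\bibitem{DGV} G. Dematteis, T. Grafke, E. Vanden-Eijnden, \emph{Rogue waves and large deviations in deep sea}, Proc. Natl. Acad. Sci. USA 115 (2018).
\bibitem{FY} C. Fan, F. Ye, \emph{On a large deviation principle for 1d cubic NLS with optimal decaying data}, preprint, 2025.
\bibitem{GGKS} M. A. Garrido, R. Grande, K. M. Kurianski, G. Staffilani, \emph{Large deviations principle for the cubic NLS equation}, Comm. Pure Appl. Math. 76 (2023); arXiv:2110.15748.
\bibitem{Gr} R. Grande, \emph{Resonant large deviations principle for the beating NLS equation}, arXiv:2408.05791.
\bibitem{GK} B. Gr\'ebert, T. Kappeler, \emph{The Defocusing NLS Equation and Its Normal Form}, Eur. Math. Soc., 2014.
\bibitem{KLT} T. Kappeler, P. Lohrmann, P. Topalov, \emph{Generic non-selfadjoint Zakharov--Shabat operators}, Math. Ann. 359 (2014).
\bibitem{KLTZ} T. Kappeler, P. Lohrmann, P. Topalov, N. T. Zung, \emph{Birkhoff coordinates for the focusing NLS equation}, Comm. Math. Phys. 285 (2009).
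\bibitem{KT} T. Kappeler, P. Topalov, \emph{Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation}, arXiv:2002.11638.
\bibitem{KoT} V. V. Kozlov, D. V. Treshchev, \emph{Weak convergence of solutions of the Liouville equation for nonlinear Hamiltonian systems}, Theoret. Math. Phys. 134 (2003).
\bibitem{Ku} S. Kuksin, \emph{Analysis of Hamiltonian PDEs}, Oxford Univ. Press, 2000.
\bibitem{KP} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).
\bibitem{Le} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.
\bibitem{LM} Y. Li, D. W. McLaughlin, \emph{Morse and Melnikov functions for NLS PDE's}, Comm. Math. Phys. 162 (1994).
\bibitem{LW} R. Liang, Y. Wang, \emph{Large deviations principle for the cubic NLS equation with slowly decaying data}, preprint, 2025.
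\bibitem{Wr} O. C. Wright, \emph{Sharp upper bound for amplitudes of hyperelliptic solutions of the focusing nonlinear Schr\"odinger equation}, Nonlinearity 32 (2019).
\bibitem{XL1} F. Xu, Y. Li, \emph{Large deviations for the nonlinear Schr\"odinger equation with randomized quasi-periodic initial data in higher dimensions: subcritical case}, arXiv:2604.17253.
\bibitem{XL2} F. Xu, Y. Li, \emph{Persistence and breakdown of the initial Gaussian rate function for 1D quasi-periodic cubic NLS}, arXiv:2611.29251.
\bibitem{Za} V. E. Zakharov, \emph{Turbulence in integrable systems}, Stud. Appl. Math. 122 (2009).
\end{thebibliography}

\end{document}
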